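\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ww}{\mathbb{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\spt}{spt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Bernstein-type theorems for $t$-graphs in Heisenberg groups]{Sharp Bernstein-type theorems for minimal $t$-graphs in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
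\subjclass{53C17, 49Q05, 53A10, 35B08}
\keywords{Bernstein problem, entire minimal graphs, Heisenberg group, sub-Riemannian geometry}

\begin{document}

\begin{abstract}
We study entire minimal $t$-graphs in the Riemannian and sub-Riemannian Heisenberg groups $\hh^n$, $n\geq 2$. We prove that in $\hh^2$ and $\hh^3$ every such graph grows at most quadratically, with a universal constant, and that this fails in $\hh^4$. Moreover, for every $n\geq 2$ we find the optimal growth exponent below which entire minimal $t$-graphs are hyperplanes. Along the way, we prove a half-space theorem for generalized solutions.
\end{abstract}

\maketitle

\section{Introduction}

The Bernstein problem asks whether the entire solutions to the minimal surface equation
\begin{equation}\tag{MS}\label{MS}
\divv\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=0
\end{equation}
on $\rr^m$ are affine. After the works of Bernstein, Fleming, De Giorgi, Almgren and Simons, the answer is known to be positive for $m\leq 7$ (cf. \cite{Simons,Giusti}), while Bombieri, De Giorgi and Giusti (cf. \cite{BDGG}) found a counterexample for $m=8$. In any dimension, solutions of at most linear growth are affine (cf. \cite[Chapter 17]{Giusti}). The Bernstein theorem thus consists of two statements. In low dimension, a solution cannot grow faster than the rate dictated by the dilations of the ambient space. In every dimension, a solution which grows slowly is affine.

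The aim of this paper is to establish both statements, in sharp form, in the Heisenberg groups. The Heisenberg group $\hh^n$ is $\rr^{2n+1}$, with points $(z,t)=(x,y,t)$, endowed with the group law
\[
(x,y,t)\cdot(x',y',t')=\Big(x+x',\,y+y',\,t+t'+\sum_{j=1}^n(x_j'y_j-x_jy_j')\Big)
\]
and with the left-invariant vector fields
\[
X_i=\frac{\partial}{\partial x_i}+y_i\frac{\partial}{\partial t},\qquad Y_i=\frac{\partial}{\partial y_i}-x_i\frac{\partial}{\partial t},\qquad T=\frac{\partial}{\partial t}.
\]
For $\eps>0$, let $g_\eps$ be the Riemannian metric for which $X_1,\ldots,Y_n,\eps T$ is an orthonormal frame. The value $\eps=0$ stands for the sub-Riemannian structure. The \emph{$t$-graph} $\{t=u(z)\}$ is minimal when
\begin{equation}\tag{$\eps$-MS}\label{eMS}
\divv\left(\frac{Du+X}{\sqrt{\eps^2+|Du+X|^2}}\right)=0,\qquad X(x,y)=(-y,x).
\end{equation}
By an \emph{entire solution} to \eqref{eMS}, for $\eps\geq 0$, we mean a function $u\in BV_{loc}(\rr^{2n})$ which minimizes the area $\int\sqrt{\eps^2+|Du+X|^2}$ under compactly supported perturbations. When $\eps>0$, the regularity theory of Pozuelo and Verzellesi (cf. \cite{PV}) shows that these are exactly the smooth solutions to \eqref{eMS}. When $\eps=0$, this is the setting of Serra Cassano and Vittone (cf. \cite{SCV}). Following Miranda (cf. \cite{Miranda,PV}), a measurable function $u:\rr^{2n}\to[-\infty,+\infty]$ is an \emph{entire generalized solution} if its subgraph $E_u=\{t<u(z)\}$ locally minimizes the perimeter. Examples of such subgraphs are the \emph{vertical half-spaces} $\{\langle z,e\rangle<c\}$.

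Affine functions solve \eqref{eMS}, but so does $u=x_1y_1$, so that the literal analogue of the Bernstein theorem is false in every $\hh^n$. The case $n=1$ has been widely studied. For $\eps=0$, entire solutions of class $C^2$ were classified in \cite{CHMY,RR}, and many Lipschitz ones were found in \cite{CHY,Ritore}. For $\eps>0$, entire solutions were classified by Fern\'andez and Mira (cf. \cite{FM}), and Manzano and Nelli (cf. \cite{MN}) proved that they grow at most cubically. We refer to \cite{Manzano} for recent progress. These results rely on tools which are specific to surfaces, such as rulings, holomorphic differentials and Lorentzian duality. For $n\geq 2$, most of the literature concerns a different problem, that of intrinsic graphs (cf. \cite{BASV,GV}), and we are not aware of any bound for the growth of entire $t$-graphs.

The dilations of $\hh^n$ single out quadratic growth. Our main result is that this rate is never exceeded when $n=2,3$.

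\begin{theorem}\label{thm:growth}
Let $n\in\{2,3\}$. There exists a constant $C_n$ such that, for any $\eps\geq 0$, any entire solution $u$ to \eqref{eMS} satisfies
\begin{equation}\label{quadratic}
\|u\|_{L^\infty(B_R)}\leq C_nR^2\qquad\text{for all sufficiently large }R.
\end{equation}
More generally, \eqref{quadratic} holds for any entire generalized solution whose subgraph is not $\emptyset$, $\hh^n$ or a vertical half-space.
\end{theorem}

No universal constant exists for $n=1$, since $u=-xy+a\,y|y|$ is an entire solution for $\eps=0$ and any $a\in\rr$ (cf. \cite{CHY,Ritore}). At the other end, the conclusion breaks down as soon as $n=4$.

\begin{theorem}\label{thm:cubic}
For any $\eps\geq 0$, there exist an entire solution $u$ to \eqref{eMS} in $\hh^4$ and $C>0$ such that $C^{-1}R^3\leq\|u\|_{L^\infty(B_R)}\leq CR^3$ for any $R\geq 1$.
\end{theorem}

Concerning slow growth, the Euclidean exponent $1$ has to be replaced by
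\[
\gamma_n=\frac{\sqrt{4n^2+4n-7}-2n+3}{2}\in(1,2),
\]
which is the positive root of $\gamma(\gamma+2n-3)=4n-4$.

\begin{theorem}\label{thm:liouville}
Let $n\geq 2$ and $\eps\geq 0$.
\begin{itemize}
\item[(i)] If $u$ is an entire solution to \eqref{eMS} and $|u|\leq C(1+|z|^\gamma)$ for some $C>0$ and some $\gamma<\gamma_n$, then $u$ is affine.
\item[(ii)] There exists an entire solution to \eqref{eMS} such that
\[
u(z)=|z|^{\gamma_n-2}(x_1^2-y_1^2)+o(|z|^{\gamma_n})\qquad\text{as }|z|\to\infty.
\]
\end{itemize}
\end{theorem}

Therefore, the order of growth of a non-affine entire minimal $t$-graph lies in $\big[\frac{\sqrt{17}-1}{2},2\big]$ in $\hh^2$ and in $\big[\frac{\sqrt{41}-3}{2},2\big]$ in $\hh^3$, and all these endpoints are attained. We do not classify the entire solutions, the constant $C_n$ is not explicit, and we do not construct superquadratic solutions for $n\geq 5$.

The core of the proof of Theorem \ref{thm:growth} is a half-space theorem which holds for every $n\geq 2$. In particular, it rules out solutions on a half-space with infinite boundary values.

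\begin{theorem}\label{thm:halfspace}
Let $n\geq 2$ and $\eps\geq 0$. If the subgraph of an entire generalized solution contains a vertical half-space, then it is either $\hh^n$ or a vertical half-space.
\end{theorem}

The main steps of our argument are the following.
\begin{itemize}
\item We prove an improvement of flatness for subgraphs which are close to a vertical half-space (cf. Proposition \ref{prop:flat}). We use the compactness scheme of De Giorgi in the form given by Savin (cf. \cite{Savin}, and also \cite{CC}). Related harmonic approximation and height estimates in $\hh^n$ are due to Monti and to Monti and Vittone (cf. \cite{Monti,MV}). In place of a Harnack inequality, we exploit the fact that the vertical derivative of a subgraph has a sign. This controls the one derivative which the horizontal perimeter does not see, so that a Euclidean truncation argument in the spirit of Stampacchia (cf. \cite{Stampacchia}) applies.
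\item By Bony's propagation of maxima (cf. \cite{Bony}, and cf. \cite{CCHY} for the case of smooth hypersurfaces), the blow-down of a minimizer which contains a vertical half-space is a vertical half-space. Together with the previous step, this proves Theorem \ref{thm:halfspace}.
\item If \eqref{quadratic} fails, suitable rescalings converge to a generalized solution which is infinite on a Euclidean perimeter minimizer of $\rr^{2n}$. When $2n\leq 7$ the latter is a half-space, and Theorem \ref{thm:halfspace} applies.
\item The exponent $\gamma_n$ comes from the linearization of \eqref{eMS} at $u=0$, which is governed by the sub-Laplacian of the sphere $S^{2n-1}$. Part (i) of Theorem \ref{thm:liouville} follows from a second improvement of flatness (cf. Proposition \ref{prop:hor}).
\item The examples are constructed by means of barriers. Those for Theorem \ref{thm:cubic} are modeled on \cite{BDGG}.
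\end{itemize}

The paper is structured as follows. Section \ref{sec:prel} collects the basic properties of minimizers. Section \ref{sec:flat} deals with the improvement of flatness near vertical hyperplanes. In Section \ref{sec:growth} we prove Theorems \ref{thm:halfspace} and \ref{thm:growth}, and in Section \ref{sec:slow} we prove Theorem \ref{thm:liouville}(i). Finally, Section \ref{sec:ex} contains the proofs of Theorem \ref{thm:liouville}(ii) and Theorem \ref{thm:cubic}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
From now on $n\geq 2$. We write $r=|z|$, we denote by $B_\rho(z)$ the Euclidean balls, and we set $B_\rho=B_\rho(0)$ and
\[
Q_\rho=\{|z|<\rho,\ |t|<\rho^2\},\qquad Q_\rho(p)=p\cdot Q_\rho.
\]
Inclusions between measurable sets are meant up to null sets. The support $\spt E$ of a set $E$ is that of the measure $\chi_E\,dz\,dt$, and $\partial E=\spt E\cap\spt E^c$. Caccioppoli sets and their reduced boundaries $\partial^*E$ are meant in the Euclidean sense. We let $\nabla_\eps=(X_1,\ldots,Y_n,\eps T)$, and we identify vectors of $\rr^{2n+1}$ with the corresponding combinations of these vector fields.

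\subsection{Monotone minimizers}
The $\eps$-perimeter $P_\eps(E,\cdot)$ of a Caccioppoli set $E$ is the total variation of $\nabla_\eps\chi_E$, and we write $\nabla_\eps\chi_E=-\nu\,P_\eps(E,\cdot)$ with $|\nu|=1$. We call $E$ an \emph{$\eps$-minimizer} if $P_\eps(E,\Om)\leq P_\eps(F,\Om)$ for any bounded open set $\Om$ and any Caccioppoli set $F$ with $E\Delta F\Subset\Om$. We call $E$ \emph{monotone} if $T\chi_E\leq 0$, i.e. if it is a subgraph. For a monotone set, $|T\chi_E|(B_\rho\times\rr)\leq|B_\rho|$, so that the $\eps$-perimeter locally controls the Euclidean one. Thus, the subgraphs of entire generalized solutions are monotone $\eps$-minimizers. A function $u\in BV_{loc}(\rr^{2n})$ is an entire solution if and only if $E_u$ is an $\eps$-minimizer (cf. \cite[Sections 5.2 and 7.1]{PV} and \cite{SCV}).

Monotone $\eps$-minimizers are preserved by left translations, by unitary maps of $z\in\mathbb C^n$, and by
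\begin{equation}\label{flip}
E\longmapsto\{(-x,y,-t):(x,y,t)\notin E\}.
\end{equation}
Moreover, if $E$ is an $\eps$-minimizer, then $E^R=\{(z,t):(Rz,R^2t)\in E\}$ is an $(\eps/R)$-minimizer. The next lemma is standard.

\begin{lemma}\label{lem:basic}
There exists $c=c(n)>0$ such that the following hold.
\begin{itemize}
\item[(i)] If $E$ is an $\eps$-minimizer, $p\in\spt E$ and $\rho\geq 2\eps$, then $|E\cap Q_\rho(p)|\geq c\rho^{2n+2}$. If $\eps=0$ and $p\in\partial E$, then $P_0(E,Q_\rho(p))\geq c\rho^{2n+1}$.
\item[(ii)] If $E_j$ are monotone $\eps_j$-minimizers and $\eps_j\to 0$, then a subsequence converges in $L^1_{loc}$ to a monotone $0$-minimizer $E$. Limits of points of $\spt E_j$ belong to $\spt E$, and the same holds for the complements.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p=0$, $d=\max\{|z|,\sqrt{\eps^2+|t|}-\eps\}$ and $m(\rho)=|E\cap\{d<\rho\}|$. Since $|\nabla_\eps d|\leq 1$, the comparison with $E\setminus\{d<\rho\}$ shows that $E\cap\{d<\rho\}$ has $\eps$-perimeter at most $2m'(\rho)$ for a.e. $\rho$. As $P_\eps\geq P_0$, the isoperimetric inequality (cf. \cite{GN}) gives $m'\geq c\,m^{\frac{2n+1}{2n+2}}$, whence $m(\rho)\geq c\rho^{2n+2}$. Now $\{d<\rho\}\subseteq Q_{2\rho}$ for $\rho\geq\eps$, and (i) follows, its second part by the relative isoperimetric inequality.

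The same comparison bounds the perimeters of the sets $E_j$ locally, so that a subsequence converges to a monotone Caccioppoli set $E$. Its minimality follows by the usual cut-and-paste argument (cf. \cite[Section 7.1]{PV}), since $P_0(E,\Om)\leq\liminf_jP_{\eps_j}(E_j,\Om)$ and $P_{\eps_j}(F,\Om)\to P_0(F,\Om)$ for any Caccioppoli set $F$. The last claim follows from (i).
\end{proof}

\subsection{Comparison with smooth barriers}
Given a smooth function $\phi$ with $\nabla_\eps\phi\neq 0$, we set $\N=\nabla_\eps\phi/|\nabla_\eps\phi|$.

\begin{lemma}\label{lem:cal}
Let $E$ be an $\eps$-minimizer and let $\phi$ be as above on an open set $\Om$. Set $S=\Om\cap\{\phi>\lambda\}$ and $A=E\cap S$, and let $\sigma$ be the $\eps$-area of $E\cap\Om\cap\{\phi=\lambda\}$. For a.e. $\lambda$ such that $A\Subset\Om$,
\begin{equation}\label{cal}
P_\eps(E,S)\leq\sigma\qquad\text{and}\qquad\frac12\int_S|\nu-\N|^2\,dP_\eps(E,\cdot)\leq-\int_A\divv\N.
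\end{equation}
In particular, if $\divv\N>0$ on $A$, then $|A|=0$.
\end{lemma}

\begin{proof}
The first inequality follows by comparing $E$ with $E\setminus A$. By the divergence theorem,
\[
\int_A\divv\N=\int_S\langle\nu,\N\rangle\,dP_\eps(E,\cdot)-\sigma\leq\int_S(\langle\nu,\N\rangle-1)\,dP_\eps(E,\cdot).\qedhere
\]
\end{proof}

Given an affine function $\ell$ on $\rr^{2n}$, let $z_\ell$ be the point where $D\ell+X$ vanishes. The map $D\ell\mapsto z_\ell$ is a linear isometry, and the graph of $(u-\ell)(z_\ell+\cdot)$ is a left translate of the graph of $u$.

\begin{lemma}\label{lem:planes}
Let $u$ be an entire solution which is bounded on a ball $B$, and let $\ell$ be affine. If $u\leq\ell$ near $\partial B$, then $u\leq\ell$ in $B$. The same holds for the opposite inequality.
\end{lemma}

\begin{proof}
We can assume that $\ell=0$. For $\phi=t$, the field $\N$ is bounded, divergence-free and smooth outside the $t$-axis. As the axis has codimension $2n$, \eqref{cal} still holds. Hence, for a.e. $\lambda>0$, we have $\nu=\N$ in $S=(B\times\rr)\cap\{t>\lambda\}$. Since $\N$ is orthogonal to $\sum_i(x_iX_i+y_iY_i)=r\partial_r$, we get $r\partial_r\chi_{E_u}=0$ in $S$, and so $E_u\cap S$ is null. The opposite inequality follows by \eqref{flip}.
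\end{proof}

We will use twice the following elementary fact. If $a:[0,\infty)\to[0,\infty)$ is Lipschitz continuous and non-increasing, and $a\leq K(-a')^{1+\theta}$ a.e. for some $K,\theta>0$, then
\begin{equation}\label{ode}
a(\lambda)=0\qquad\text{for any }\lambda\geq\tfrac{1+\theta}{\theta}\big(Ka(0)^\theta\big)^{\frac1{1+\theta}}.
\end{equation}

\section{Improvement of flatness near vertical hyperplanes}\label{sec:flat}

We say that $E$ is \emph{$\delta$-flat in $Q_\rho$} if there exists a unit vector $e\in\rr^{2n}$ such that
\[
Q_\rho\cap\{\langle z,e\rangle<-\delta\rho\}\subseteq Q_\rho\cap E\subseteq\{\langle z,e\rangle<\delta\rho\}.
\]

\begin{proposition}\label{prop:flat}
There exist $\eta,\delta_0\in(0,1)$, depending only on $n$, with the following property. Let $\eps,\delta\leq\delta_0$, and let $E$ be a monotone $\eps$-minimizer with $0\in\partial E$. If $E$ is $\delta$-flat in $Q_1$, then it is $\frac\delta2$-flat in $Q_\eta$.
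\end{proposition}

We use the volume-preserving coordinates $(x_1,w)$, where
\[
w=(\hat z,s)\in\rr^{2n},\qquad \hat z=(x_2,\ldots,x_n,y_1,\ldots,y_n),\qquad s=t+x_1y_1.
\]
In these coordinates $T=\partial_s$, $X_1=\partial_{x_1}+2y_1\partial_s$ and $Y_1=\partial_{y_1}$, while $X_i$ and $Y_i$ keep their form for $i\geq 2$. The fields $X_2,\ldots,X_n,Y_1,\ldots,Y_n$, which we rename $Z_1,\ldots,Z_{2n-1}$, act only on $w$. Since $n\geq 2$, they generate the Carnot group $\ww=\{x_1=0\}\simeq\rr\times\hh^{n-1}$, and $\Delta_\ww=\sum_iZ_i^2$ is hypoelliptic. If $\phi=x_1-\delta\psi(w)$, then $\nabla_\eps\phi$ has components $1-2\delta y_1\partial_s\psi$, $-\delta Z_i\psi$ and $-\delta\eps\partial_s\psi$, so that
\begin{equation}\label{divN}
\divv\N=-\delta\big(\Delta_\ww\psi+\eps^2\partial_s^2\psi\big)+O(\delta^2)\qquad\text{as }\delta\to 0,
\end{equation}
locally uniformly in $w$ and uniformly in $\eps\in[0,1]$.

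\begin{proof}[Proof of Proposition \ref{prop:flat}]
The constant $\eta$ will be fixed in Step 5. Assume by contradiction that the statement fails along a sequence $E_j$ with $\eps_j,\delta_j\to 0$. We can assume that $e=e_1$ for any $j$. Let $O=\{|\hat z|<\frac12,\ |s|<\frac12\}$, so that $\{|x_1|<\frac14\}\times O\subseteq Q_1$, and consider the stretched sets
\[
F_j=\{(\xi,w)\in(-3,3)\times O:(\delta_j\xi,w)\in E_j\}.
\]
They contain $\{\xi<-1\}$ and are contained in $\{\xi<1\}$. In this proof $C$ depends only on $n$.

\smallskip
\emph{Step 1: the basic estimate.} Let $B\subseteq O$ be open, and let $\psi\in C^\infty(\overline B)$ satisfy $\psi\geq-2$ in $B$ and $\psi\geq 2$ on $\partial B$. Let $L=\sup|D\psi|$ and $M=1+L+\sup|D^2\psi|$. For $\lambda>0$, set
\[
\tilde A=F_j\cap\{w\in B,\ \xi>\psi+\lambda\},\qquad U=\{w\in B:(\psi(w)+\lambda,w)\in F_j\}.
\]
We claim that, for $j$ large and for a.e. $\lambda>0$, the total variations of the derivatives of $\chi_{\tilde A}$ satisfy
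\begin{equation}\label{basic}
\|\partial_\xi\chi_{\tilde A}\|\leq C|U|,\qquad\|D_w\chi_{\tilde A}\|\leq C\Big(\sqrt{M|U||\tilde A|}+L|U|\Big).
\end{equation}
We drop the index $j$ and we apply Lemma \ref{lem:cal} to $\phi=x_1-\delta\psi$ on $\{|x_1|<\frac14\}\times B$, at the level $\delta\lambda$. The set $A$ is $\tilde A$ before stretching, so that $|A|=\delta|\tilde A|$. Moreover, $\sigma\leq 2|U|$ and $|\divv\N|\leq C\delta M$. Hence
\begin{equation}\label{excess}
P_\eps(E,S)\leq 2|U|,\qquad\int_S|\nu-\N|^2\,dP_\eps(E,\cdot)\leq C\delta^2M|\tilde A|.
\end{equation}
For any vector field $Z$ of our frame, the measure $Z\chi_A$ is the sum of the restriction of $Z\chi_E$ to $S$ and of a measure concentrated on $\{\phi=\delta\lambda\}$, which has density $\chi_U\,Z\phi$ with respect to $dw$. The measure $T\chi_A$ has zero integral, and $T\chi_E$ has a sign. Therefore
\begin{equation}\label{vertical}
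|T\chi_E|(S)\leq\delta L|U|,\qquad\|T\chi_A\|\leq 2\delta L|U|.
\end{equation}
The $Z_i$-component of $\N$ is at most $C\delta L$. By \eqref{excess} and the Cauchy--Schwarz inequality,
\[
\|Z_i\chi_A\|\leq C\delta\Big(\sqrt{M|U||\tilde A|}+L|U|\Big),\qquad\|X_1\chi_A\|\leq C|U|.
\]
The partial derivatives in $w$ are bounded combinations of $Z_1,\ldots,Z_{2n-1},T$, while $\partial_{x_1}=X_1-2y_1T$. Stretching leaves $\|\partial_{x_1}\chi_A\|$ unchanged and divides $\|D_w\chi_A\|$ by $\delta$. This proves \eqref{basic}.

\smallskip
\emph{Step 2: compactness.} Let $O'\Subset O$, and apply Step 1 with $B=O$, $\psi=-2$ on $O'$ and $\lambda\in(0,\frac12)$. By \eqref{basic}, the sets $F_j$ have bounded Euclidean perimeter in $(-3,3)\times O'$. Hence, up to a subsequence, $F_j\to F$ in $L^1$. At the points where the $X_1$-component of $\nu$ is negative we have $|\nu-\N|\geq\frac12$. By \eqref{excess} and \eqref{vertical}, the positive part of $\partial_\xi\chi_{F_j}$ then has mass $O(\delta_j)$ over $O'$. So $\partial_\xi\chi_F\leq 0$, which means that $F=\{\xi<v(w)\}$ for some measurable $v:O\to[-1,1]$.

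Let $v^+(w)$ be the largest $\xi$ such that $(\xi,w)$ is a subsequential limit of points of $\spt F_j$, and let $v^-(w)$ be the smallest $\xi$ such that $(\xi,w)$ is a subsequential limit of points of $\spt F_j^c$, complements being taken in $(-3,3)\times O$. Then $v^+$ is upper semicontinuous, $v^-$ is lower semicontinuous and $v^-\leq v^+$.

\smallskip
\emph{Step 3: $v^+=v^-=v$ at every Lebesgue point $w_0$ of $v$.} For $\rho>0$ small, apply Step 1 with
\[
B=B_\rho(w_0),\qquad\psi(w)=v(w_0)+3\rho^{-2}|w-w_0|^2,
\]
so that $L\leq C/\rho$ and $M\leq C/\rho^2$. The function $a_j(\lambda)=|\tilde A|$ satisfies $-a_j'(\lambda)=|U|$. Gagliardo's inequality $|\tilde A|^{2n}\leq\|\partial_\xi\chi_{\tilde A}\|\,\|D_w\chi_{\tilde A}\|^{2n}$ and \eqref{basic} give
\[
a_j\leq\frac C\rho|U|^{\frac1{2n}}\Big(\sqrt{|U|a_j}+|U|\Big).
\]
As $|U|^{\frac1{2n}}\leq C\rho$, it follows that $a_j\leq C\rho^{-1}(-a_j')^{1+\frac1{2n}}$. Moreover, $\limsup_ja_j(0)\leq\int_B|v-v(w_0)|$. By \eqref{ode},
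\[
v^+(w_0)\leq v(w_0)+C\Big(\rho^{-2n}\int_{B_\rho(w_0)}|v-v(w_0)|\,dw\Big)^{\frac1{2n+1}}.
\]
Letting $\rho\to 0$ we get $v^+(w_0)\leq v(w_0)$. By \eqref{flip}, we also have $v^-(w_0)\geq v(w_0)$.

\smallskip
\emph{Step 4: $v$ is $\Delta_\ww$-harmonic.} Let $B\Subset O$ be open, and let $h\in C(\overline B)$ be $\Delta_\ww$-harmonic in $B$, with $v^+\leq h$ on $\partial B$. Assume that $v^+>h$ somewhere in $B$. For $\kappa>0$ small, $\psi=h-\kappa y_1^2$ satisfies
\[
\max_{\partial B}(v^+-\psi)<\lambda<\max_{\overline B}(v^+-\psi)
\]
for all $\lambda$ in an interval. For such $\lambda$ and $j$ large, the sets $F_j\cap\{w\in B,\ \xi>\psi+\lambda\}$ lie over a fixed compact subset of $B$, and infinitely many of them have positive measure. Since $\Delta_\ww\psi=-2\kappa$, this contradicts Lemma \ref{lem:cal} and \eqref{divN}. Hence $v^+$ is $\Delta_\ww$-subharmonic, and so $\Delta_\ww v^+\geq 0$ in the sense of distributions (cf. \cite[Chapters 7 and 8]{BLU}). Likewise $\Delta_\ww v^-\leq 0$. By Step 3, $\Delta_\ww v=0$.

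\smallskip
\emph{Step 5: conclusion.} By hypoellipticity, $v$ has a smooth representative, with interior bounds depending only on $n$. Every point is then a Lebesgue point, so that $v^+=v^-=v$ everywhere. Hence, locally uniformly in $O$,
\[
\{\xi<v-o(1)\}\subseteq F_j\subseteq\{\xi<v+o(1)\}.
\]
Since $0\in\partial E_j$, we have $v(0)=0$. Thus there exists $b\in\rr^{2n-1}$ such that $|v-\langle b,\hat z\rangle|\leq C\eta^2$ on $\{|\hat z|\leq\eta,\ |s|\leq 2\eta^2\}$ for any $\eta\leq\frac14$. We fix $\eta$ with $C\eta\leq\frac14$. For $j$ large, $E_j$ is then $\frac{\delta_j}2$-flat in $Q_\eta$ in the direction of $(1,-\delta_jb)$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:flat}
Let $\eps\geq 0$, and let $E$ be a monotone $\eps$-minimizer with $0\in\partial E$. If $E$ is $\delta_0$-flat in $Q_R$ for arbitrarily large $R$, then $E$ is a vertical half-space.
\end{corollary}

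\begin{proof}
Fix $\rho>\eps/\delta_0$. Given $R\geq\rho$ as in the statement, let $k$ be the largest integer with $\eta^kR\geq\rho$. Applying Proposition \ref{prop:flat} to $E^R,E^{\eta R},\ldots$, we find that $E$ is $2^{-k}\delta_0$-flat in $Q_{\eta^kR}$, and hence $2^{-k}\delta_0\eta^{-1}$-flat in $Q_\rho$. Letting $R\to\infty$, we see that $E$ coincides with a vertical half-space in $Q_\rho$. As $\rho$ is arbitrary, the claim follows.
\end{proof}

\section{Quadratic growth of entire $t$-graphs}\label{sec:growth}

\subsection{The half-space theorem}
Let $H=\{x_1<0\}$, so that $\partial H=\ww$.

\begin{lemma}\label{lem:touch}
Let $E$ be a $0$-minimizer such that $H\subseteq E$ and $0\in\partial E$. Then $E$ has Euclidean density $\frac12$ at $\mathcal H^{2n}$-a.e. point of $\ww$.
\end{lemma}

\begin{proof}
The set $K=\ww\cap\partial E=\ww\cap\spt E^c$ is closed and non-empty. We claim that $K=\ww$. Otherwise, by Chow's theorem, $K$ is not invariant under the flow of some $Z_i$. By Bony's theorem (cf. \cite[Th\'eor\`eme 2.1]{Bony}), there exists a Euclidean ball $B_\rho(w_1)\subseteq\ww$ whose closure meets $K$ exactly at a point $w_0\in\partial B_\rho(w_1)$, and such that $\langle Z_i(w_0),w_0-w_1\rangle\neq 0$. For $\beta$ large, the function
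\[
\psi(w)=e^{-\beta|w-w_1|^2}-e^{-\beta\rho^2}
\]
satisfies $\Delta_\ww\psi>0$ on the closure of a small ball $B$ centered at $w_0$. By compactness, there exists $\kappa>0$ such that $\spt E^c$ contains no point $(x_1,w)$ with $x_1\leq\kappa$, $w\in\partial B$ and $\psi(w)\geq-\kappa$. Since $\spt E^c\subseteq\{x_1\geq 0\}$, for $\delta>0$ small and $0<\lambda<\delta\kappa$ the set
\[
A=E^c\cap\{w\in B,\ x_1<\delta\psi+\lambda\}
\]
is compactly contained in $\rr\times B$. It has positive measure, because $w_0\in K$ and $\psi(w_0)=0$. By \eqref{divN}, the field $\N$ associated with $\phi=\delta\psi-x_1$ has positive divergence. This contradicts Lemma \ref{lem:cal} applied to $E^c$, and the claim follows.

By Lemma \ref{lem:basic}, $P_0(E,Q_\rho(p))\geq c\rho^{2n+1}$ for any $p\in\ww$ and any $\rho>0$, while $\mathcal H^{2n}(\ww\cap Q_\rho(p))$ is a constant multiple of $\rho^{2n+1}$. Vitali's covering lemma and outer regularity give $\mathcal H^{2n}(N)\leq CP_0(E,N)$ for any Borel set $N\subseteq\ww$. We conclude by choosing $N=\ww\setminus\partial^*E$.
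\end{proof}

\begin{lemma}\label{lem:half}
Let $E$ be a monotone $0$-minimizer such that $H\subseteq E$ and $0\in\partial E$. Then $E=H$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:touch}, the monotone set $F=E\setminus H$ has density $0$ at a.e. point of $\ww$. Hence $P_0(E,\cdot)=P_0(H,\cdot)+P_0(F,\cdot)$. If $F\Delta F'\Subset\Om$, then
\[
P_0(H,\Om)+P_0(F,\Om)\leq P_0(H\cup F',\Om)\leq P_0(H,\Om)+P_0(F',\Om),
\]
so that $F$ is a $0$-minimizer. Assume that $|F|>0$. By Lemma \ref{lem:basic}, along a sequence $R\to\infty$ we have $F^R\to F_\infty$ and $E^R\to H\cup F_\infty$. Both limits are $0$-minimizers which have $0$ as a boundary point. Lemma \ref{lem:touch}, applied to $H\cup F_\infty$, shows that $F_\infty$ has density $0$ at a.e. point of $\ww$. Applied to $F_\infty^c$, it shows that this density is $\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:halfspace}]
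Let $E\neq\hh^n$ be a monotone $\eps$-minimizer which contains a vertical half-space. Up to a left translation and a unitary map, $0\in\partial E$ and $\{x_1<c\}\subseteq E$ for some $c\in\rr$. By Lemma \ref{lem:basic}, along a sequence $R\to\infty$ the sets $E^R$ converge to a set as in Lemma \ref{lem:half}, that is, to $H$. By the last claim of Lemma \ref{lem:basic}, they are eventually $\delta_0$-flat in $Q_1$. We conclude by Corollary \ref{cor:flat}.
\end{proof}

\subsection{The growth estimate}
The restriction on the dimension enters only through the next lemma.

\begin{lemma}\label{lem:large}
Let $n\in\{2,3\}$. There exists $C=C(n)$ with the following property. If $\eps\leq 1/C$, $E_u$ is an $\eps$-minimizer, $0\in\partial E_u$ and $\|u\|_{L^\infty(B_1)}>C$, then $E_u$ is $\delta_0$-flat in $Q_1$.
\end{lemma}

\begin{proof}
Otherwise, there exists a sequence of counterexamples $E_j=E_{u_j}$ with $\eps_j\to 0$ and $\|u_j\|_{L^\infty(B_1)}\to\infty$. By \eqref{flip} and Lemma \ref{lem:basic}, we can assume that $\operatorname{ess\,sup}_{B_1}u_j\to+\infty$ and that $E_j$ converges to a $0$-minimizer $E=E_u$ with $0\in\partial E$.

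Fix $t\geq 0$. For $j$ large, the connected set $\overline{B_1}\times\{t\}$ meets $\spt E_j$. By monotonicity, it also meets $\spt E_j^c$ at $(0,t)$. Hence it meets $\partial E_j$ and, in the limit, $\partial E$. By Lemma \ref{lem:basic}(i), $|B_2\cap\{u>t-2\}|$ is bounded below by a positive constant independent of $t$. Therefore $N_+=\{u=+\infty\}$ has positive measure.

The downward translates of $E$ converge to $N_+\times\rr$, which is thus a $0$-minimizer. On vertical cylinders $P_0$ agrees with the Euclidean perimeter, and so $N_+$ is a Euclidean perimeter minimizer in $\rr^{2n}$ (cf. \cite[Sections 5.6 and 7.1]{PV}). Moreover, $N_+\neq\rr^{2n}$, because $0\in\partial E$. Since $2n\leq 7$, Simons' theorem implies that $N_+$ is a half-space (cf. \cite[Chapter 17]{Giusti}). By Theorem \ref{thm:halfspace}, $E$ is a vertical half-space. But then $E_j$ is $\delta_0$-flat in $Q_1$ for $j$ large, a contradiction.
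\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Assume that $E_u$ is not $\emptyset$, $\hh^n$ or a vertical half-space, and suppose first that $0\in\partial E_u$. By Corollary \ref{cor:flat}, for all large $R$ the $(\eps/R)$-minimizer $(E_u)^R$ is not $\delta_0$-flat in $Q_1$. By Lemma \ref{lem:large}, $\|u\|_{L^\infty(B_R)}\leq CR^2$ for all large $R$. In general, we move a point of $\partial E_u$ to the origin by a left translation. This translates the variable of $u$ and adds an affine function to it, so that \eqref{quadratic} holds with $C_n=2C$.
\end{proof}

\section{Entire $t$-graphs of slow growth}\label{sec:slow}

\subsection{The linearized equation}
For a smooth function $u$, \eqref{eMS} reads $\M(u)=0$, where
\begin{equation}\label{operator}
\begin{split}
\M(u)&=(\eps^2+|Du+X|^2)\Delta u-D^2u(Du+X,Du+X)\\
&=\eps^2\Delta u+\M_1u+\M_2(u)+\M_3(u).
\end{split}
\end{equation}
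Here $\M_k$ is homogeneous of degree $k$ in $u$ and does not depend on $\eps$. Writing $\Theta u=\langle X,Du\rangle$, we have $D^2u(X,X)=\Theta^2u+r\partial_ru$, and hence
\[
\M_1=(r\partial_r)^2+(2n-3)\,r\partial_r+\Delta_b,\qquad\Delta_b=\Delta_{S^{2n-1}}-\Theta^2.
\]
Equivalently, $\M_1v=r^3\divv(r^{-1}D^\perp v)$, where $\perp$ denotes the component orthogonal to $X$. Since $n\geq 2$, the distribution $X^\perp$ is bracket-generating on $\rr^{2n}\setminus\{0\}$, so that $\M_1$ is hypoelliptic there. On the spherical harmonics of bidegree $(p,q)$, the operator $-\Delta_b$ acts as
\[
\mu_{pq}=(p+q)(p+q+2n-2)-(p-q)^2=4pq+(2n-2)(p+q).
\]
Let $\gamma_{pq}\geq 0$ solve $\gamma(\gamma+2n-3)=\mu_{pq}$. The other root is negative. We have $\gamma_{pq}=p+q$ if $p+q\leq 1$, and $\gamma_{pq}\geq\gamma_{20}=\gamma_n$ otherwise.

Let now $\M_1v=0$ and $|v|\leq 1$ in $B_1\setminus\{0\}$. Being bounded, the $(p,q)$-component of $v$ is homogeneous of degree $\gamma_{pq}$. The components with $p+q\leq 1$ add up to an affine function $\ell$, and $(v-\ell)(r\,\cdot)$ has norm at most $Cr^{\gamma_n}$ in $L^2(S^{2n-1})$. By hypoellipticity and scaling,
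\begin{equation}\label{lineardecay}
|D\ell|\leq C,\qquad|v-\ell|\leq Cr^{\gamma_n}\quad\text{for }0<r\leq\tfrac12,
\end{equation}
where $C=C(n)$.

\subsection{Improvement of flatness near the horizontal hyperplane}

\begin{proposition}\label{prop:hor}
Let $1<\gamma<\gamma_n$. There exist $\eta,\delta_1\in(0,1)$ and $C>0$ with the following property. Let $\eps,\delta\leq\delta_1$, and let $u$ be an entire solution with $|u|\leq\delta$ in $B_1$. Then there exists an affine function $\ell$ such that $|z_\ell|\leq C\delta$ and $|u-\ell|\leq\eta^\gamma\delta$ in $B_\eta(z_\ell)$.
\end{proposition}

\begin{proof}
Let $C$ be as in \eqref{lineardecay}, and fix $\eta<\frac16$ with $C(3\eta)^{\gamma_n}<\eta^\gamma$. Assume by contradiction that the statement fails along a sequence $u_j$ with $\eps_j,\delta_j\to 0$, and set $v_j=u_j/\delta_j$. We claim that a subsequence of $v_j$ converges in $L^\infty_{loc}(B_1\setminus\{0\})$ to a solution $v$ to $\M_1v=0$. Granted this, let $\ell$ be as in \eqref{lineardecay}. For $j$ large, $|u_j-\delta_j\ell|\leq\eta^\gamma\delta_j$ in $B_{3\eta}\setminus B_\eta$, and hence in $B_{2\eta}$ by Lemma \ref{lem:planes}. Since $|z_{\delta_j\ell}|\leq C\delta_j\leq\eta$, we reach a contradiction. We prove the claim in three steps.

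\smallskip
\emph{Step 1: compactness.} Let $\Om\Subset B_1\setminus\{0\}$ be an annulus, and let $\psi\in C^\infty(\overline\Om)$ satisfy $\psi\geq 2$ on $\partial\Om$. For $\lambda>0$, set $g=(v_j-\psi-\lambda)^+$ and $U=\{g>0\}$. We apply Lemma \ref{lem:cal} to $\phi=t-\delta_j\psi$ at the level $\delta_j\lambda$. With constants depending on $\Om$ and $\psi$, and for $j$ large, we have $\sigma\leq C|U|$, $|\divv\N|\leq C\delta_j$ and $|A|=\delta_j\int g$. A vector field on $\Om$ which is orthogonal to $X$ is horizontal when regarded as a vector field on $\Om\times\rr$, and the component of $\N$ along it is $O(\delta_j)$. As in the proof of \eqref{basic}, we deduce that, for a.e. $\lambda$,
\begin{equation}\label{basic2}
\|D^\perp g\|\leq C\Big(|U|^{\frac12}\Big(\int g\Big)^{\frac12}+|U|\Big).
\end{equation}
Choosing $\psi=-2$ on a given compact set and $\lambda\in(0,\frac12)$, we see that the measures $D^\perp v_j$ are locally bounded. By the compact embedding for H\"ormander vector fields (cf. \cite{GN}), a subsequence of $v_j$ converges a.e. to a function $v$ with $|v|\leq 1$.

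\smallskip
\emph{Step 2: the limit equation.} Let $\Phi_j(a)=(\eps_j^2+|a|^2)^{\frac12}$ and
\[
G_j(z,p)=\delta_j^{-2}\big(\Phi_j(X+\delta_jp)-\Phi_j(X)-\delta_j\langle D\Phi_j(X),p\rangle\big).
\]
Then $G_j$ is convex in $p$, $0\leq G_j\leq|p|^2/2r$, and $G_j\to|p^\perp|^2/2r$ smoothly on compact subsets of $\{z\neq 0\}$. Since $D\Phi_j(X)$ is divergence-free, $v_j$ minimizes $\int G_j(z,Dv_j)$, understood as a convex function of a measure. Let $\psi$ be smooth, and let $\zeta=\chi^2$ with $\chi\in C_c^\infty(B_1\setminus\{0\})$ and $0\leq\chi\leq 1$. Comparing $v_j$ with $(1-\zeta)v_j+\zeta\psi$ and using convexity, we get
\[
\int\zeta\,G_j(z,Dv_j)\leq\int_{\{\zeta>0\}}\zeta\,G_j\Big(z,D\psi+(\psi-v_j)\frac{D\zeta}\zeta\Big)\,dz.
\]
The right-hand side converges by dominated convergence. For any smooth vector field $q$, the left-hand side is at least
\[
\int\zeta\big(G_j(z,q)-\langle D_pG_j(z,q),q\rangle\big)\,dz-\int v_j\divv\big(\zeta D_pG_j(z,q)\big)\,dz.
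\]
Letting $j\to\infty$ and taking the supremum over $q$, we find that $D^\perp v\in L^2_{loc}$ and
\[
\int\frac\zeta r\,|D^\perp v|^2\,dz\leq\int_{\{\zeta>0\}}\frac\zeta r\,\Big|D^\perp\psi+(\psi-v)\frac{D^\perp\zeta}\zeta\Big|^2dz.
\]
By the density of smooth functions (cf. \cite{GN}), we can choose $\psi=v+\varphi$, where $\varphi$ is any smooth function supported in $\{\zeta=1\}$. Hence $v$ minimizes $\int r^{-1}|D^\perp v|^2$. So $\M_1v=0$, and $v$ is smooth in $B_1\setminus\{0\}$.

\smallskip
\emph{Step 3: uniform convergence.} Given a compact set $K\subseteq\Om$, we apply Step 1 to a function $\psi\geq v$ such that $\psi=v$ on $K$. The function $a_j(\lambda)=\int g$ satisfies $-a_j'=|U|$ and $a_j(0)\to 0$. The Sobolev inequality for H\"ormander vector fields (cf. \cite{GN}) gives $a_j\leq C|U|^\theta\|D^\perp g\|$ for some $\theta>0$. By \eqref{basic2}, $a_j\leq C(-a_j')^{1+\theta}$, and \eqref{ode} yields $v_j\leq v+o(1)$ on $K$. The opposite inequality follows by \eqref{flip}.
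\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}(i)]
Assume that $|u|\leq C(1+r^{\gamma'})$, with $1\leq\gamma'<\gamma<\gamma_n$. Let $\eta$ and $\delta_1$ be as in Proposition \ref{prop:hor}. Set $r_k=\eta^{-k}r_0$, where $r_0=1+\eps/\delta_1$. For any $m$, we have $|u|\leq\kappa_mr_m^\gamma$ in $B_{r_m}$, where $\kappa_m=2Cr_m^{\gamma'-\gamma}$ decays geometrically. Let $m$ be so large that $\kappa_m\leq\delta_1$. Starting from $\ell_{m,m}=0$, and applying Proposition \ref{prop:hor} repeatedly after left translations and dilations, we find affine functions $\ell_{m,k}$, for $k=m,\ldots,0$, such that the points $z_{m,k}=z_{\ell_{m,k}}$ satisfy
\begin{equation}\label{iteration}
|u-\ell_{m,k}|\leq\kappa_mr_k^\gamma\ \text{ in }B_{r_k}(z_{m,k}),\qquad|z_{m,k}-z_{m,k-1}|\leq C\kappa_mr_k^{\gamma-1}.
\end{equation}
Setting $z_m=z_{m,0}$, for $m$ large we get
\begin{equation}\label{centres}
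|z_{m,k}-z_m|\leq C\kappa_mr_k^{\gamma-1}\leq\frac{\eta\, r_k}8\qquad\text{for any }k\leq m.
\end{equation}

We claim that $z_m$ converges. Let $d=|z_m-z_{m+1}|$, and let $k\geq 0$ be the smallest integer with $d\leq r_k/4$. Since $z_{m,m}=z_{m+1,m+1}=0$, \eqref{centres} gives $k\leq m$. By \eqref{iteration}, both $\ell_{m,k}$ and $\ell_{m+1,k}$ differ from $u$ by at most $\kappa_mr_k^\gamma$ in $B_{r_k/2}(z_m)$. Hence their gradients differ by at most $C\kappa_mr_k^{\gamma-1}$, and so $d\leq C\kappa_mr_k^{\gamma-1}$ by \eqref{centres}. For $m$ large, this is incompatible with $d>\eta r_k/4$. Thus $k=0$ and $d\leq C\kappa_mr_0$, which is summable.

As $(z_m)_m$ is bounded and $\kappa_m\to 0$, \eqref{iteration} shows that on any ball $u$ is a uniform limit of affine functions. Hence $u$ is affine.
\end{proof}

\section{Construction of the examples}\label{sec:ex}

For $\eps>0$, the Dirichlet problem for \eqref{eMS} on a ball, with smooth boundary datum, has a smooth solution (cf. \cite[Theorem 1.3]{PV}). The comparison principle and the strong maximum principle hold (cf. \cite[Chapters 3 and 10]{GT}). Moreover, by the interior gradient estimates of \cite[Theorem 1.2]{PV}, a locally bounded sequence of solutions on balls which exhaust $\rr^{2n}$ subconverges to an entire solution. In both constructions below we fix $\eps_0>0$, and the bounds we obtain are uniform in $\eps\in(0,\eps_0]$. The case $\eps=0$ then follows from Lemma \ref{lem:basic}(ii).

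\subsection{A solution of critical growth}

\begin{proof}[Proof of Theorem \ref{thm:liouville}(ii)]
Let $\gamma=\gamma_n$ and $\varphi=r^{\gamma-2}(x_1^2-y_1^2)$, so that $\M_1\varphi=0$. Let $\mathcal P_a$ be the space of finite sums of functions
\[
\eps^{2i}\,r^b(\log r)^k\,Y(z/r),\qquad i,k\in\mathbb N\cup\{0\},\quad b\leq a,\quad Y\in C^\infty(S^{2n-1}).
\]
The map $\M_1:\mathcal P_a\to\mathcal P_a$ is onto. Indeed, with $\tau=\log r$,
\[
\M_1(r^bP)=r^b\big(\partial_\tau^2+(2b+2n-3)\partial_\tau+b(b+2n-3)+\Delta_b\big)P.
\]
As $\mu_{pq}\to\infty$, the operator $b(b+2n-3)+\Delta_b$ has a finite-dimensional kernel, and it is invertible on the smooth functions orthogonal to it. On the latter, we solve for the coefficients of the polynomial $P$ by descending induction on the degree in $\tau$. On the kernel, we are left with an ordinary differential equation with constant coefficients, which has a polynomial solution.

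By \eqref{operator}, $\M(\varphi)\in\mathcal P_{2\gamma-2}$. Moreover, if $V\in\mathcal P_\gamma$ and $\M(V)\in\mathcal P_a$ with $a<\gamma$, and if $W\in\mathcal P_a$ solves $\M_1W=-\M(V)$, then $\M(V+W)\in\mathcal P_{a+\gamma-2}$. Since $\gamma<2$, after finitely many steps we obtain $V\in\varphi+\mathcal P_{2\gamma-2}$ such that $\M(V)=O(r^{-1})$ as $r\to\infty$.

For $R$ large, let $h=100R^\gamma(R/r)^{\frac12}$. On $\{r\geq R\}$ we have $|V|\leq 2r^\gamma$, $\M_1h=-(n-\frac74)h$ and
\[
\M(V\pm h)=\mp\big(n-\tfrac74\big)h+O(R^{\gamma-2}h)+O(r^{-1}).
\]
We fix $R$ so large that $V+h$ is a supersolution and $V-h$ is a subsolution on $\{r\geq R\}$. With $c=90R^\gamma$, we have $V+h>c$ for $r=R$ and $V+h<c$ for $r=4R$. Define
\[
\overline u=c\ \text{ in }B_R,\qquad\overline u=\min\{c,V+h\}\ \text{ in }B_{4R}\setminus B_R,\qquad\overline u=V+h\ \text{ outside }B_{4R}.
\]
Near each point, $\overline u$ is a minimum of smooth supersolutions. Define $\underline u$ symmetrically by means of $-c$ and $V-h$. For $\rho>4R$, the solution on $B_\rho$ with boundary datum $V$ lies between $\underline u$ and $\overline u$, by the strong maximum principle. Letting $\rho\to\infty$, we get an entire solution with $|u-V|\leq h$ outside $B_{4R}$.
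\end{proof}

\subsection{A solution of cubic growth in $\hh^4$}
We write $z=(z',z'')\in\mathbb C^2\times\mathbb C^2$, $|z'|=r\cos\vartheta$ and $|z''|=r\sin\vartheta$, and we set
\[
\omega=\cos2\vartheta=\frac{|z'|^2-|z''|^2}{r^2},\qquad\Gamma=\{|z'|>|z''|\}.
\]
The boundary of $\Gamma$ is the Simons cone. If $u$ depends only on $|z'|$ and $|z''|$, then $\Theta u=\Theta|Du|^2=0$, and \eqref{operator} becomes
\begin{equation}\label{reduced}
\M(u)=\M_3(u)+(\eps^2+r^2)\Delta u-r\partial_ru,\qquad\M_3(u)=|Du|^3\divv\Big(\frac{Du}{|Du|}\Big).
\end{equation}
In particular, $\M(-u)=-\M(u)$ for such functions.

Let $\varphi=r^3g(\omega)$ on $\Gamma$, with $g,g'>0$, and let $p=2\omega g'/3g$. The angle $\beta$ between $D\varphi$ and the radial direction satisfies $\tan\beta=p\tan2\vartheta$. Since the volume element is proportional to $r^7\sin^32\vartheta\,dr\,d\vartheta$, we have $r\divv(D\varphi/|D\varphi|)=\cos\beta\,(7-6p-\partial_\vartheta\beta)$. As $|D\varphi|\cos\beta=3r^2g$, we obtain
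\begin{equation}\label{M3}
\M_3(\varphi)=-3rg\,|D\varphi|^2\,\Xi,\qquad\Xi=6p-7+\frac{2p-2\omega(1-\omega^2)p'}{\omega^2+(1-\omega^2)p^2}.
\end{equation}
Moreover,
\begin{equation}\label{derivs}
|D\varphi|^2=r^4\big(9g^2+4(1-\omega^2)(g')^2\big),\qquad\Delta\varphi=r\big(27g+4(1-\omega^2)g''-16\omega g'\big).
\end{equation}

\begin{lemma}\label{lem:barriers}
Let $\underline u=r^3\omega$. There exists $\overline u\in C^\infty(\Gamma)\cap C(\overline\Gamma)$, vanishing on $\partial\Gamma$, such that $\underline u\leq\overline u\leq C(1+r^3)$ and $\M(\overline u)\leq 0\leq\M(\underline u)$ in $\Gamma$ for any $\eps\in(0,\eps_0]$.
\end{lemma}

\begin{proof}
For $g=\omega$ we have $p=\frac23$, so that $\Xi\leq 0$. As $\Delta\underline u=11r\omega$, \eqref{reduced} gives $\M(\underline u)\geq 8r^3\omega\geq 0$.

Let now $\xi=\omega^{\frac14}$, $g=\omega e^{6\xi}$ and $\varphi=r^3g$, so that $p=\frac23+\xi$. The numerator in \eqref{M3} is at least $\frac43+\frac32\xi$. The denominator is at most $p^2$ if $\xi\geq\frac13$, and at most $p^2(1+\frac94\xi^8)$ otherwise. Since $(\frac43+\frac32\xi)p^{-2}\leq 3$ and
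\[
6p-7+\frac{\frac43+\frac32\xi}{p^2}=\frac{\frac32\xi+45\xi^2+54\xi^3}{(2+3\xi)^2}\geq\frac38\,\xi,
\]
we get $\Xi\geq\frac38\xi-\frac{27}43^{-7}\xi\geq\frac13\xi$. By \eqref{M3} and \eqref{derivs},
\[
|D\varphi|^2\geq 4r^4,\qquad\M_3(\varphi)\leq-4r^5\omega^{\frac54},\qquad\Delta\varphi\leq C_0\,r\,\omega^{-\frac34}
\]
for an absolute constant $C_0$. We set $\overline u=\Psi(\varphi)$, where
\[
\Psi(\varphi)=K\int_0^\varphi\big(1+\tau^{-\frac18}\big)^6d\tau
\]
and $K\geq 1$ is to be chosen. Clearly $\underline u\leq\overline u\leq C(1+r^3)$, and $-\varphi\Psi''/\Psi'=\frac34(1+\varphi^{\frac18})^{-1}$. Writing $f^2=\eps^2+r^2$ and using $r^3\omega\leq\varphi\leq e^6r^3\omega$, we deduce from \eqref{reduced} that
\[
\frac{\M(\overline u)}{\Psi'}\leq(\Psi')^2\M_3(\varphi)+f^2\Big(\Delta\varphi+\frac{\Psi''}{\Psi'}|D\varphi|^2\Big)\leq\frac{f^2r}{\omega^{\frac34}}\left(C_0-\frac{c_0}{\omega^{\frac14}(1+\varphi^{\frac18})}-c_0\Big(\frac{\varphi\Psi'}{fr}\Big)^2\right)
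\]
for an absolute constant $c_0>0$. The right-hand side is negative if $\omega^{\frac14}(1+\varphi^{\frac18})\leq c_0/C_0$. Otherwise $\omega\geq c(1+\varphi)^{-\frac12}$, so that $r^3\leq C\varphi(1+\varphi)^{\frac12}$, with constants independent of $K$. In this case, if $\varphi\geq 1$, then $fr\leq C\varphi$ and $\varphi\Psi'\geq K\varphi$. If $\varphi\leq 1$, then $fr\leq C\varphi^{\frac13}$ and $\varphi\Psi'\geq K\varphi^{\frac14}$. Hence $\varphi\Psi'\geq Kfr/C$, and $\M(\overline u)\leq 0$ for $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $u_\rho$ be the solution to \eqref{eMS} on $B_\rho$ with boundary datum $\rho(|z'|^2-|z''|^2)$. By uniqueness, $u_\rho$ is invariant under $U(2)\times U(2)$, i.e. it depends only on $|z'|$ and $|z''|$. By \eqref{reduced}, $-u_\rho(z'',z')$ solves the same Dirichlet problem. Hence $u_\rho(z',z'')=-u_\rho(z'',z')$, and $u_\rho$ vanishes on $\partial\Gamma\cap B_\rho$. By Lemma \ref{lem:barriers} and the comparison principle, $\underline u\leq u_\rho\leq\overline u$ in $\Gamma\cap B_\rho$. Letting $\rho\to\infty$, we obtain an entire solution $u$ such that $|u|\leq C(1+r^3)$ in $\rr^8$ and $u\geq r^3\omega$ in $\Gamma$.
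\end{proof}

\end{document}
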